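\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bV}{\mathbf V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cas}{Cas}

\begin{document}
\title{The Uniqueness of Determinantal Tangent Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma_{pq}$ be the cone of real $p\times q$ matrices of rank less than $q$, where $q\geq3$ and $p$ is large. We prove that if a multiplicity one copy of $\Sigma_{pq}\times\R^k$ is a tangent cone of a stationary integral varifold, in any codimension, at a point or at infinity, then it is the only tangent cone there and is approached at a power rate. For each $r$ the same holds for the matrices of rank at most $r$, outside a set of sizes $(p,q)$ of density zero. These cones have arbitrarily many nested singular strata.\\

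\noindent{\it Keywords}: tangent cone, determinantal variety, stationary varifold, Jacobi field\\
{\it MSC}: 49Q05, 49Q20, 53A10
\end{abstract}

\maketitle

\section{introduction}
Let $M_{pq}$ be the space of real $p\times q$ matrices with the inner product $\tr(X^TY)$, and let $1\leq r<q\leq p$. The matrices of rank at most $r$ form the {\it determinantal variety} $Y_r$. Its regular part is the connected manifold $Z_r$ of matrices of rank $r$, and its singular set is $Y_{r-1}$. Its singularities are therefore nested $r$ deep. Bordemann, Choe and Hoppe \cite{BCH} showed that all strata $Z_r$ of $\Sigma_{pq}=Y_{q-1}$ are minimal (cp.~\cite{Ko}). With the exception of $\Sigma_{qq}$, the cones $Y_r$ even minimize area, over $\mathbb Z$ or modulo $2$ \cite{KL}, \cite{CJZ}.

Minimal cones matter as models for singularities, and the first question about such a model is whether a minimal variety that resembles it along one sequence of scales must converge to it. For multiplicity one cones with smooth link this is true, by Allard--Almgren \cite{AA} and Simon \cite{S1}. For singular links the problem is open in general. It has been solved for certain cylinders over cones with smooth link (\cite{S3}, \cite{S4}, \cite{Sz}, \cite{CL}, and most recently \cite{HZ}, \cite{L}), for certain polyhedral cones (\cite{T}, \cite{CES}), and when the variety itself is complex analytic (\cite{Siu}). We know of no earlier result for arbitrary stationary varifolds that allows cones of unbounded depth.

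In this paper we prove one. For $k,l\geq0$ let
\[
\bC=Y_r\times\R^k\times\{0\}\subset M_{pq}\times\R^k\times\R^l=\R^N,\qquad n=\dim\bC=r(p+q-r)+k,
\]
regarded as a varifold of multiplicity one. Give the Grassmannian $\mathrm G_r(\R^q)$ the Hilbert--Schmidt metric of $\mathrm{Hom}(W,W^\perp)$. Let $\mathcal R_{qr}$ consist of the eigenvalues of its connection Laplacian on functions and on sections of the bundle $W\mapsto W^\perp$.

\begin{theorem}\label{main}
For every $r$ there is a number $K$ with the following property. Suppose that $p\geq q+K$ and that either
\begin{itemize}
\item[(A)] $q=r+1\geq3$, so that $Y_r=\Sigma_{pq}$, or
\item[(B)] $q\geq K$ and $\dist(p+q,\mathcal R_{qr})\geq K$.
\end{itemize}
Then for all $k,l\geq0$ there is $\alpha>0$ such that:
\begin{itemize}
\item[(i)] Every stationary integral $n$-cone in $\R^N$ sufficiently close to $\bC$ as a varifold is the image of $\bC$ under an orthogonal map.
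\item[(ii)] If an integral $n$-varifold $\bV$ with bounded mean curvature has $\bC$ as a tangent cone at $0$, then it has no other, and $\dist(x,\bC)=O(|x|^{1+\alpha})$ on $\spt\bV$ as $x\to0$.
\item[(iii)] If a stationary integral $n$-varifold $\bV$ in $\R^N$ has $\bC$ as a tangent cone at infinity, then it has no other, and $\dist(x,\bC)=O(|x|^{1-\alpha})$ on $\spt\bV$ as $x\to\infty$.
\end{itemize}
\end{theorem}

For fixed $r$, the pairs $(p,q)$ in a sector $q\leq p\leq Tq$ that are not covered lie at bounded distance from the lines $p=q,3q,5q,\ldots$ (see Section 5). So the exceptions have density zero.

The general plan, a barrier that prevents concentration at the singular set together with a classification of Jacobi fields, is that of Simon \cite{S4} and Sz\'ekelyhidi \cite{Sz} for cylindrical hypercones. Here neither a Hardt--Simon foliation nor an explicit spectrum is available. We show instead that the minors defining $Y_r$ give a single barrier for all strata (Section 2), and we find the Jacobi fields of degree one by letting the size of the matrices grow (Section 3). For Jacobi fields in rank one, where the link of $Y_1$ is smooth, see Carducci--Tortone \cite{CT}.

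\section{Level-Set Estimate}
\noindent Write $x=(X,y,z)\in\R^N$, and let $\sigma_1\geq\ldots\geq\sigma_q$ be the singular values of $X$. On $\bC_{\rm reg}=Z_r\times\R^k$ we use the functions
\[
w=\sigma_1\cdots\sigma_r,\qquad s=\sigma_1^{-2}+\ldots+\sigma_r^{-2}.
\]
Let $t_1\geq\ldots\geq t_{q+r+1}$ be the numbers $\sigma_i^2$ (with {\it ordinary} indices) together with $r+1$ copies of $|z|^2/(r+1)$ (with {\it special} indices). Put
\[
\Phi=e_{r+1}(t),\qquad F=\sqrt\Phi,
\]
$e_j$ being the elementary symmetric polynomials. The $t_i$ are the squared singular values of the block diagonal matrix made of $X$ and $r+1$ columns $z/\sqrt{r+1}$, so $\Phi$ is the sum of the squares of its minors of order $r+1$. Thus $F$ is locally Lipschitz, is homogeneous of degree $r+1$, and vanishes exactly on $\bC$. Since $\Phi\geq t_{r+1}^{r+1}$,
\begin{equation}\label{dist}
\dist(x,\bC)^{r+1}\leq CF(x),
\end{equation}
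while for $x\in\bC_{\rm reg}$ and a normal vector $v$ at $x$,
\begin{equation}\label{near}
w|v|\leq F(x+v)=w|v|+O(|v|^3).
\end{equation}

\begin{theorem}\label{convex}
If $p-q\geq r^2+19r$, there is $\beta>0$ such that, wherever $F>0$,
\[
\tr_T\nabla^2(F^4)\geq\beta F^4/t_r\qquad\text{for every $n$-plane }T\subset\R^N.
\]
\end{theorem}

\begin{proof}
Writing $t|i$ and $t|ij$ for $t$ with the indicated entries omitted, let
\begin{gather*}
e=e_r(t),\quad\mu_i=e_r(t|i),\quad m_{ij}=e_r(t|ij),\quad g_{ij}=e_{r-1}(t|ij),\quad b_{ij}=\sqrt{t_it_j}\,g_{ij},\\
\tau=\mu_{r+1},\qquad M=\mu_1+\ldots+\mu_r,
\end{gather*}
with $g_{ii}=0$. Then $\mu_1\leq\mu_2\leq\ldots\leq e$ and $\mu_i=m_{ij}+t_jg_{ij}$, so that
\begin{equation}\label{between}
m_{ij}\leq\mu_i\leq m_{ij}+b_{ij}\leq\mu_j\qquad(i<j).
\end{equation}
Choose a set $I$ of $r$ indices at random, with probability $e^{-1}\prod_{i\in I}t_i$, and let $h$ be the number of its elements that exceed $r$. Then $\mathbb P(i\notin I)=\mu_i/e$. Hence $M=e\,\mathbb Eh$, any $r+1$ of the $\mu_i$ have sum at least $e$, and $\tau\geq e/(r+1)$.

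At least one special index exceeds $r$. So $\mu_i\geq\tau$ for all special $i$, with equality if $i\leq r$. If $r'$ is the number of ordinary indices $\leq r$, this gives $(r-r')\tau\leq M$.

Let $\mathcal G=\nabla^2(\Phi^2)/4\Phi=\frac12\nabla^2\Phi+\frac1{2\Phi}\nabla\Phi\otimes\nabla\Phi$. We use
\begin{equation}\label{threshold}
\tr_T\mathcal G\geq n\tau-\tr(\tau-\mathcal G)_+ .
\end{equation}
We may assume that $X$ is diagonal and that $z$ lies on the first axis. By symmetry under changes of sign of rows and columns, $\mathcal G$ then splits into blocks. We bound their contributions to $\tr(\tau-\mathcal G)_+$.

{\it The $y$-directions} contribute $k\tau$. {\it The other $z$-axes} have eigenvalue $\mu_i$ with $i$ special and contribute nothing. {\it The last $p-q$ rows} have the eigenvalues $\mu_i$ with $i$ ordinary, and contribute $(p-q)(r\tau-M)$.

{\it The two off-diagonal entries belonging to ordinary indices $i<j$} have eigenvalues $m_{ij}\pm b_{ij}$. By (\ref{between}) they contribute at most
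\[
\begin{array}{ll}
2\tau&\text{if }j\leq r,\\
2\tau-m_{ij}+(b_{ij}-\tau)_+\leq2\tau-m_{ij}+b_{ij}^2/4\tau&\text{if }i\leq r<j,\\
\mu_i-m_{ij}+b_{ij}\leq(t_i+t_j)g_{ij}&\text{if }r<i.
\end{array}
\]
The middle bound is nonnegative, so we may sum it over all $i\leq r$, ordinary or not. Let $\mathcal O$ be the set of the $q-r'$ ordinary indices exceeding $r$, and $h'=|I\cap\mathcal O|\leq h$. Then
\begin{gather*}
\sum_{i<j\text{ in }\mathcal O}(t_i+t_j)g_{ij}=e\,\mathbb E\,h'(q-r'-h')\leq e\,\mathbb E\,h(q-r'-h')=\sum_{i\leq r,\,j\in\mathcal O}m_{ij},\\
\sum_{i\leq r<j}b_{ij}^2\leq e^2\sum_{i\leq r<j}\mathbb P(j\in I,\,i\notin I)=e^2\,\mathbb Eh^2\leq reM .
\end{gather*}
So all pairs together contribute at most
\[
r(r-1)\tau+2r(q-r)\tau+2rM+\tfrac14r(r+1)M.
\]

{\it The diagonal of $X$ and the first $z$-axis.} Here $\mathcal G$ is the restriction to a subspace of $\R^{q+r+1}$ of
\[
\diag(\mu_i)+4uu^T/\Phi-\mathcal N,\qquad u_i=\sqrt{t_i}\,\mu_i,\qquad\mathcal N=2uu^T/\Phi-2(b_{ij}).
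\]
As $\log e_{r+1}$ is concave \cite{ML}, $\mathcal N\geq0$. If $\Pi$ projects onto $u^\perp$, it follows that $\mathcal N\leq2\Pi\mathcal N\Pi+4uu^T/\Phi$. The contribution is therefore at most $r\tau+2\tr\Pi\mathcal N\Pi$. Choose a set $I'$ of $r+1$ indices with probability $\Phi^{-1}\prod_{i\in I'}t_i$. Then
\[
\tr\Pi\mathcal N\Pi=\frac{2\sum b_{ij}u_iu_j}{|u|^2}
=\frac{2\,\mathbb E\sum_{i\neq j\text{ in }I'}\mu_i\mu_j}{\mathbb E\sum_{i\in I'}\mu_i}
\leq4r\,\mathbb E\sum_{i\in I',\ i\neq\max I'}\mu_i .
\]
The last sum is at most $M+e\,|\{1,\ldots,r\}\setminus I'|$. Newton's inequality for $t|i$ gives $\mathbb P(i\notin I')\leq\mathbb P(i\notin I)$, so its expectation is at most $2M$. This block thus contributes at most $r\tau+16rM$.

The multiples of $\tau$ add up to exactly $n\tau$, and (\ref{threshold}) gives
\[
\tr_T\mathcal G\geq\big(p-q-18r-\tfrac14r(r+1)\big)M\geq\mu_r .
\]
Finally $t_r\mu_r\geq t_1\cdots t_{r+1}\geq\Phi/\binom{q+r+1}{r+1}$.
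\end{proof}

We shall use this through the following form of the maximum principle \cite{W}. If an $n$-varifold has mean curvature at most $H$, and a $C^2$ function $f$ restricted to its support has a local maximum at $x$, then $\tr_T\nabla^2f(x)\leq H|\nabla f(x)|$ for some $n$-plane $T$.

\begin{lemma}\label{max}
Let $p-q\geq r^2+19r$ and $\zeta=1-|x|^2$. There are $\eta\in(0,1)$ and $C$ such that the following holds. Let $\bV$ be an $n$-varifold in $B_2$ with mean curvature at most $H\leq1$, and let $\zeta^nF$ attain a positive maximum over $\spt\bV\cap B_1$ at $x_0$. Then $\sqrt{t_r}\geq\eta\zeta$ or $F\leq CH$ at $x_0$.
\end{lemma}

\begin{proof}
Apply the maximum principle to $f=F^4-(\zeta^nF)^4(x_0)\,\zeta^{-4n}$. It gives $\beta F^4/t_r\leq CF^4\zeta^{-2}+CHF^3$ at $x_0$. If $t_r<\eta^2\zeta^2$ with $\eta$ small, the first term on the right is absorbed.
\end{proof}

\section{Jacobi Fields}
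\noindent From now on we assume the hypotheses of Theorem \ref{main}. Put $a=p-r$, $b=q-r$ and $c=a+b$. Up to Lemma \ref{linear}, all implied constants depend only on $r$, and $K$ is taken large compared with them. Note that $K\leq c\leq2p-K$.

Write $X\in Z_r$ as $X=USV^T$, where $S\in GL_r$, and $U=(u_1\ldots u_r)$, $V=(v_1\ldots v_r)$ are orthonormal frames in $\R^p$, $\R^q$. For variations with $U^T\dot U=0=V^T\dot V$ one has
\[
|\dot X|^2=|\dot S|^2+|\dot US|^2+|\dot VS^T|^2,
\]
so the volume element is $w^c\,dU\,dS\,dV$. The normal space in $M_{pq}$ is $U^\perp\otimes V^\perp$. Let $S$ be diagonal. By the Schur complement formula, the second fundamental form sends the pair $\xi\otimes v_i$, $u_i\otimes\xi'$ (with $\xi\perp U$, $\xi'\perp V$) to $\sigma_i^{-1}\xi\otimes\xi'$, and has no other components.

We treat normal fields ($\kappa=1$) and functions ($\kappa=0$) together. The latter account for the directions in $\R^l$. Let $D_i$ be the covariant derivative along the variations that move only $u_i$, into $U^\perp$. Let $D_i'$ be the same for $V$. The Jacobi operator of $Z_r$, or for $\kappa=0$ its Laplacian, is
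\begin{equation}\label{J}
J=\Delta-\sum_{i,j}(SS^T)^{-1}_{ij}D_i^*D_j-\sum_{i,j}(S^TS)^{-1}_{ij}D_i'^*D_j'+2\kappa s,
\end{equation}
where $\Delta=\Delta_S+c\langle S^{-T},\nabla_S\rangle$.

Let $\gamma$ be the probability measure on $Z_r$ with density proportional to $e^{-|X|^2/2}$. Norms and inner products are those of $L^2(\gamma)$. Put
\[
\mathcal L=-J+X\cdot\nabla,\qquad\mathcal F(v)=\int|\nabla v|^2d\gamma,\qquad\mathcal E(v)=\mathcal F(v)-2\kappa\int s|v|^2d\gamma .
\]
Thus $\mathcal E$ is the quadratic form of $\mathcal L$, and Jacobi fields homogeneous of degree $d$ satisfy $\mathcal Lv=dv$. The vector field $\nabla\log w$ has squared length $s$ and $\gamma$-divergence $(c-1)s-r$. Integration by parts gives
\begin{equation}\label{hardy}
\int s\,d\gamma=\frac r{c-1},\qquad(c-2)\int s|v|^2d\gamma\leq\mathcal F(v)+r\|v\|^2 .
\end{equation}
Let $\mathcal D$ be the space of fields with $\int(|\nabla v|^2+(1+s)|v|^2)\,d\gamma<\infty$. Cutting off in $\sigma_r$ and $|X|$ shows that compactly supported fields are dense in it. We realize $\mathcal L$ as the self-adjoint operator with form domain $\mathcal D$.

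\begin{theorem}\label{jacobi}
Let $0\neq v\in\mathcal D$ satisfy $\mathcal Lv=dv$ for an integer $d\leq1$. Then $v$ is {\rm trivial}, meaning that one of the following holds:
\begin{itemize}
\item $d=0$, and $v$ is a constant function or the normal part of a constant matrix;
\item $d=1$, and $v$ is a linear function or the normal part of a skew linear vector field on $M_{pq}$.
\end{itemize}
\end{theorem}

\begin{proof}
By (\ref{hardy}), $d\in\{0,1\}$. The group $O(p)\times O(q)$ commutes with $\mathcal L$ and preserves the trivial fields. So it suffices to reach a contradiction when $v$ has norm $1$, lies in one isotypic component, and is orthogonal to the trivial fields.

\medskip\noindent{\it Step 1: the frames.} The frames $U$ form the space $O(p)/O(a)$, on which $O(r)$ acts from the right. On sections of $U^\perp$, or on functions,
\[
\Lambda:=\sum_iD_i^*D_i=\Cas_{O(p)}-\kappa(a-1)-\Cas_{O(r)} .
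\]
By the branching law, the $O(p)$-types that occur are partitions $\lambda$ with at most $r+1$ parts and $|\lambda|\geq\kappa$. Call $\ell=|\lambda|-\kappa$ the {\it level}. On such a type $\Cas_{O(p)}=\sum\lambda_i(\lambda_i+p-2i)$, and restricting weights shows $0\leq\Cas_{O(r)}\leq\sum\lambda_i(\lambda_i+r)$. Hence
\begin{equation}\label{level}
\ell p-C(\ell+1)\leq\Lambda\leq\ell p+C(\ell+1)^2 .
\end{equation}
By Frobenius reciprocity, level $0$ consists of the sections $e^\perp$, $e\in\R^p$, or of the constants. On these $D_i^*D_i=\kappa$. Level $1$ is spanned by
\[
\xi_i=(Au_i)^\perp\quad(A^T=\pm A),\qquad\text{or}\qquad\xi_i=\langle e,u_i\rangle .
\]
Since $D_j^*D_j$ is the connection Laplacian of the sphere $S^a$ on which $u_j$ moves,
\begin{equation}\label{xi}
D_j^*D_j\,\xi_i=\kappa\xi_i\quad(j\neq i),\qquad D_i^*D_i\,\xi_i=(a+\kappa\pm2\kappa)\xi_i .
\end{equation}
The Casimir formula and (\ref{xi}) hold likewise for $V$ and $\Lambda'=\sum D_i'^*D_i'$, whose eigenvalues are therefore integers. In case (B) the description of the levels holds for $V$ as well.

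\medskip\noindent{\it Step 2: the singular values.} Absorbing the orthogonal polar factor of $S$ into $U$, write $X=UPV^T$ with $P$ positive definite. A field becomes a function of $P$ with values in the Hilbert space $\mathcal H$ of sections over the pairs $(U,V)$, equivariant under the diagonal action of $O(r)$. The law $\nu$ of $P$ has density proportional to $e^{-\Psi}$, where
\[
\Psi=\tfrac12|P|^2-c\log\det P-\sum_{i<j}\log(\sigma_i+\sigma_j).
\]
Put $G=P^2=S^TS$ and $Z=G/c-1$. By Laplace's method, for any fixed $t$,
\begin{equation}\label{laplace}
Z=O(c^{-1/2}),\qquad cG^{-1}=O(1)\qquad\text{in }L^t(\nu).
\end{equation}
Error terms depending on $P$ are understood in this sense.

The product of the $\sigma_i+\sigma_j$ is the determinant of the linear action of $P$ on $\bigwedge^2\R^r$. So $\nabla^2\Psi\geq1+c\sigma_1^{-2}$. The minimum of $\Psi$ is at $P_0=\sqrt{c+(r-1)/2}$. Let $B$ be the ball of radius $c^{1/4}$ about $P_0$. Integrating the divergence of $(P-P_0)f^2e^{-\Psi}$ gives
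\[
c^{1/2}\int_{P\notin B}f^2d\nu\leq\int|P-P_0|^2f^2d\nu\leq C\int(f^2+|\nabla f|^2)\,d\nu .
\]
On $B$ we have $c\sigma_1^{-2}=1+o(1)$. So $\nu|_B$ has Poincar\'e constant at most $\frac12+o(1)$ by \cite{BL}. Together these give
\begin{equation}\label{poincare}
\int|\nabla f|^2d\nu\geq\tfrac32\mathrm{Var}_\nu f,\qquad\int\big(|\nabla f|^2+3c\sigma_1^{-2}f^2\big)d\nu\geq\tfrac32\int f^2d\nu .
\end{equation}

\medskip\noindent{\it Step 3: reduction to the frames.} Let $L=\Lambda+\Lambda'$, and let $\mathcal H^-\subset\mathcal H$ be the spectral subspace where $L\leq3c$. Let $\mathcal W$ be its $O(r)$-invariant part, viewed as fields independent of $P$. We have
\[
\mathcal F(u)=\|\nabla_Su\|^2+\int Q_{G^{-1}}(u)\,d\nu,\quad Q_R(u)=\sum R_{ij}\big(\langle D_iu,D_ju\rangle_{\mathcal H}+\langle D_i'u,D_j'u\rangle_{\mathcal H}\big),
\]
where $|\nabla_Su|\geq|\nabla_Pu|$ and $Q_{G^{-1}}(u)\geq\sigma_1^{-2}\langle Lu,u\rangle_{\mathcal H}$. If $u\perp\mathcal W$, its $\mathcal H^-$-part has $\nu$-mean zero. Applying the first inequality of (\ref{poincare}) to this part and the second to the rest yields
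\begin{equation}\label{gap}
\mathcal F(u)\geq\tfrac32\|u\|^2\qquad(u\perp\mathcal W).
\end{equation}

Let $\phi\in\mathcal W$ have norm $1$. Its levels in $U$ are bounded by (\ref{level}), and so is $\Cas_{O(r)}$. The polar factor of $S$ has derivative $O(1/\sigma_r)$, hence $\|\nabla_S\phi\|^2=O(1/c)$. By (\ref{hardy}) and invariance, $\int G^{-1}d\nu=1/(c-1)$. For $u\perp\mathcal W$ we have $\int Q_{1/c}(u,\phi)\,d\nu=\langle u,L\phi\rangle/c=0$, while diagonalizing $G$ shows
\[
|Q_{G^{-1}-1/c}(u,\phi)|\leq|Z|\,Q_{G^{-1}}(u)^{1/2}\,(3c\sigma_r^{-2})^{1/2}.
\]
With (\ref{hardy}), (\ref{laplace}) and (\ref{gap}) we obtain
\[
\mathcal E(\phi)=c^{-1}\langle L\phi,\phi\rangle+O(c^{-1}),\qquad|\mathcal E(u,\phi)|\leq Cc^{-1/2}\mathcal F(u)^{1/2}.
\]
Now decompose $v=\phi+u$ with $\phi\in\mathcal W$, $u\perp\mathcal W$. Testing $\mathcal Lv=dv$ against $u$ gives $\frac14\mathcal F(u)\leq\mathcal E(u)-d\|u\|^2=-\mathcal E(u,\phi)$. Testing it also against $\phi$, we find
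\begin{equation}\label{reduced}
\|u\|^2+\mathcal F(u)=O(c^{-1}),\qquad\langle L\phi,\phi\rangle=dc+O(1).
\end{equation}
Since $\Lambda'\geq0$ and $c\leq2p-K$, (\ref{level}) shows that the level $\ell$ of $\phi$ in $U$ is at most $d$. So $\phi$ is a sum of terms
\[
\xi(U)\otimes f(V)\quad(\ell=0),\qquad\text{or}\qquad\sum_i\xi_i(U)\otimes f_i(V)\quad(\ell=1),
\]
where $f$ is $O(r)$-invariant and $(f_i)$ transforms as a vector. As $\phi$ is isotypic, $\Lambda'$ acts on all of them as one integer $\lambda'$, and (\ref{reduced}) reads
\begin{equation}\label{lambda}
\lambda'=d(p+q)-\ell p+O(1).
\end{equation}

\medskip\noindent{\it Step 4: $\ell=d$.} We extend $\phi$ to a field $\psi$ homogeneous of degree $d$. Then
\begin{equation}\label{orth}
\langle v,J\psi\rangle=-\langle v,(\mathcal L-d)\psi\rangle=0 .
\end{equation}
In case (A) let $\eta\in S^r$ be a unit vector spanning $V^\perp$. There $\lambda'=O(1)$, so the $f$ and $f_i$ lie in a fixed finite-dimensional space.

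Let $d=0$ and $\psi=\phi$. If $\kappa=0$, then $\mathcal F(v)=0$ and $v$ is constant. Let $\kappa=1$. In case (B), $f$ has level $0$ by (\ref{level}) and (\ref{lambda}). In case (A), (\ref{J}) gives $cJ\psi=(r-\lambda')\phi+o(1)$, so $\lambda'=r$ by (\ref{orth}). Then $f=\varphi(\eta)\eta$ with $\varphi$ linear. In both cases $\phi$ is trivial. This is impossible, as $v$ is close to $\phi$ and orthogonal to it.

Let $d=1$ and $\psi=\sum S_{ij}\,\xi_i\otimes f_j$, summed over the terms of $\phi$. Then $c^{-1/2}\psi=\phi+o(1)$, and it suffices to show that $\psi$ is trivial. At diagonal $S$, (\ref{J}) and (\ref{xi}) give
\begin{equation}\label{Jpsi}
J\psi=\sum_i\xi_i\otimes\Big[(b\mp2\kappa)\sigma_i^{-1}f_i-\sigma_i\sum_j\sigma_j^{-2}(D_j'^*D_j'-\kappa)f_i\Big].
\end{equation}

In case (B) the $f_i$ have level $1$. For $\kappa=0$, $\psi$ is then linear. For $\kappa=1$ we have $f_i=(A'v_i)^\perp$ with $A'$ symmetric or skew, and $\psi=(AXA'^T)^\perp$. If $A$ and $A'$ had the same symmetry, the bracket would be $\mp4\sigma_i^{-1}f_i$. Then $\sqrt c\,J\psi=\mp4\phi+o(1)$, contrary to (\ref{orth}). So they have opposite symmetry, and $X\mapsto AXA'^T$ is skew.

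In case (A), (\ref{Jpsi}) gives $\sqrt c\,J\psi=(1\mp2\kappa+\kappa r-\lambda')\phi+o(1)$. So $\lambda'=1$ if $\kappa=0$, and $\lambda'=r+1\mp2$ if $\kappa=1$. The $f_i$, respectively $\langle f_i,\eta\rangle$, are the components in the frame $V$ of a vector field on $S^r$ of parity $(-1)^\kappa$, on which $\Lambda'$ is the connection Laplacian. Its eigenfields are, for $j\geq1$:
\begin{itemize}
\item gradients of harmonics of degree $j$, with eigenvalue $j(j+r-1)-r+1$ and parity $(-1)^{j-1}$;
\item divergence-free fields of degree $j$, with eigenvalue $j(j+r-1)-1$ and parity $(-1)^j$.
\end{itemize}
For $\kappa=0$ this leaves gradients of linear functions. For $\kappa=1$ it leaves Killing fields when $A$ is symmetric, and gradients of quadratic forms when $A$ is skew. In each case $\psi$ is trivial.

\medskip\noindent{\it Step 5: $d=1$, $\ell=0$.} Now $\lambda'\in\mathcal R_{qr}$ and $\lambda'=p+q+O(1)$. This is excluded in case (B). In case (A) we have $\lambda'=j(j+r-1)$ with $j\equiv\kappa$ mod $2$, and $p=c+r-1$. Write
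\[
\lambda'=c+\kappa r+m,\qquad m\in\mathbb Z,\quad m=O(1).
\]
We shall see that the eigenvalue misses $1$ by a term of order $c^{-2}$, even when $m=0$.

Under $O(r)$, the harmonics of degree $j$ on $S^r$ decompose into the spaces $\mathcal Y_0,\ldots,\mathcal Y_j$ of harmonics in a variable $\omega\in S^{r-1}$. By equivariance, the $i$-th of the remaining generators of $\mathfrak{so}(r+1)$ acts, for a suitable choice of phases, as $\sqrt{-1}\,M_i$. Here $M_i$ is multiplication by $\omega_i$, with the blocks between $\mathcal Y_t$ and $\mathcal Y_{t+1}$ scaled by numbers $a_t>0$. The Casimir identity $\sum M_i^2=\lambda'-t(t+r-2)$ on $\mathcal Y_t$ gives $a_t^2=\lambda'-t(t+r-1)$. The multiplicity space of our isotypic component thus consists of $O(r)$-invariant functions $\psi(G,\omega)$, even and of degree at most $j$ in $\omega$. On it
\[
\mathcal L=-\Delta+S\cdot\nabla_S+\sum(G^{-1})_{ii'}M_iM_{i'}-\kappa s .
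\]
Here $\mathcal W$ corresponds to the constants. By (\ref{gap}), (\ref{hardy}) and the min-max principle, the spectrum on this space lies in $\{1\}\cup[\frac54,\infty)$. So for every $\psi$ in the domain of $\mathcal L$,
\begin{equation}\label{temple}
0\leq\langle(\mathcal L-1)\psi,\psi\rangle\leq4\|(\mathcal L-1)\psi\|^2 .
\end{equation}

Let $\mathcal L^0$ arise by replacing $M_i$ with $\sqrt{\lambda'}\,\omega_i$. Put
\[
g=\omega^TG\omega,\quad h=g\,\omega^TG^{-1}\omega-1,\quad f=-\frac14\Big(h-\frac{r-1}c\Big),\quad\psi=\sqrt{\frac g{p+1}}\,(1+f).
\]
On functions of $G$, $\Delta$ and $\gamma$ agree with the Laplacian and the Gaussian measure for the Gram matrix $G$ of $r$ vectors in $\R^{p+1}$. Hence
\[
(\mathcal L^0-1)\sqrt g=W\sqrt g,\qquad W=\frac{\lambda'(1+h)-p}g-\kappa s=\frac mc-4f+O(c^{-3/2}).
\]
For $\omega=e_1$, the variable $1/(G^{-1})_{ii}$ has law $\chi^2_{c+1}$ and is independent of $g$ if $i>1$, and $h$ is a quotient $\chi^2_{r-1}/\chi^2_{c+1}$ of independent variables. Therefore
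\begin{gather*}
\int(1+h)\,d\nu=\frac{p-1}{c-1},\qquad\int gs\,d\nu=\frac{r(p+1)-2}{c-1},\qquad\int f^2d\nu=\frac{r-1}{8c^2}+O(c^{-3}),\\
\int Wg\,d\nu=\frac{m(p-1)+(r-1)(1-2\kappa)}{c-1},\qquad\int f\,d\nu=O(c^{-2}).
\end{gather*}
The function $h$ is homogeneous of degree $0$ in $G$ and equals $|Z\omega|^2-(\omega^TZ\omega)^2+O(|Z|^3)$. Differentiating gives $\Delta f=-4f+O(c^{-3/2})$ and $\nabla f=O(c^{-1})$. As $\nabla\log g=O(c^{-1/2})$, we get
\begin{equation}\label{res}
(\mathcal L^0-1)\psi=\frac mc+O(c^{-3/2}),
\end{equation}
and
\begin{equation}\label{ray}
\begin{split}
\langle(\mathcal L^0-1)\psi,\psi\rangle&=\frac1{p+1}\int\big(W(1+f)^2+|\nabla f|^2\big)g\,d\nu\\
&=\frac{m(p-1)+(r-1)(1-2\kappa)}{(c-1)(p+1)}-\frac{r-1}{2c^2}+O(c^{-5/2}).
\end{split}
\end{equation}

We claim that (\ref{res}) and (\ref{ray}) persist for $\mathcal L$, once $\psi$ is projected onto $\mathcal Y_0\oplus\ldots\oplus\mathcal Y_{10}$. The Taylor term of $\psi$ of order $t$ in $Z$ has degree at most $2t$ in $\omega$. So the projection changes $\psi$ and $\mathcal L^0\psi$ by $O(c^{-3})$. On these harmonics $R_{ii'}=M_iM_{i'}-\lambda'\omega_i\omega_{i'}$ is $O(1)$. Let $\mathring Z=\omega^TZ\omega-\frac1r\tr Z\in\mathcal Y_2$. Split $\psi=\psi_0+\psi_+$, where $\psi_0=1+O(c^{-1/2})$ is the $\mathcal Y_0$-part, so that $\psi_+=\frac12\mathring Z+O(c^{-1})$. We have $a_0a_1-\lambda'=-\frac r2+O(c^{-1})$, and $\sum R_{ii}$ is $0$ on $\mathcal Y_0$ and $-2r$ on $\mathcal Y_2$. For $R=\mathcal L-\mathcal L^0=\sum(G^{-1})_{ii'}R_{ii'}$ this gives
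\[
R\psi_0\in\mathcal Y_2,\qquad R\psi_0=\frac r{2c}\mathring Z+O(c^{-2}),\qquad R\psi_+=-\frac rc\mathring Z+O(c^{-2}).
\]
Thus $R\psi=O(c^{-3/2})$. In $\langle R\psi,\psi\rangle=2\langle R\psi_0,\psi_+\rangle+\langle R\psi_+,\psi_+\rangle$ the leading terms cancel, leaving $O(c^{-5/2})$. This proves the claim.

Now (\ref{temple}) first forces $m=0$. It then gives
\[
(r-1)\big(\tfrac12-2\kappa\big)c^{-2}=O(c^{-5/2}),
\]
which is false for large $c$, because $r\geq2$.
\end{proof}

We return to $\bC$, and from here on constants may depend on $p,q,r,k,l$. For normal fields on $\bC_{\rm reg}$ put $\|v\|_\rho^2=\rho^{-n-2}\int_{\bC\cap B_\rho}|v|^2$.

\begin{lemma}\label{linear}
There are $\delta>0$ and $C$ such that the following holds. If $v$ is a Jacobi field on $\bC_{\rm reg}\cap B_1$ with $w|v|$ bounded, then there is $A_0\in\mathfrak{so}(N)$ with
\[
\|v-(A_0x)^\perp\|_{2\theta}\leq C\theta^\delta\big(\|v\|_1+\|v-(Ax)^\perp\|_{\theta^2}\big)
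\]
for all $A\in\mathfrak{so}(N)$ and $0<\theta<\frac14$.
\end{lemma}

\begin{proof}
Let $\Gamma=\bC_{\rm reg}\cap\partial B_1$. Applied to fields of degree zero, (\ref{hardy}) gives $(c-2)\int_\Gamma s|\phi|^2\leq\int_\Gamma(|\nabla\phi|^2+C|\phi|^2)$. The sublevel sets of $s$ in $\Gamma$ are compact. So the Friedrichs extension of the Jacobi operator of $\Gamma$ has discrete spectrum, with orthonormal eigenfields $\phi_j$.

The function $sw^{-2}$ is locally integrable on $\bC$, since the volume element contains $w^c$. By Caccioppoli's inequality with cutoffs in $\sigma_r$, both $s|v|^2$ and $|\nabla v|^2$ are integrable on $\bC\cap B_\rho$ for $\rho<1$. We may therefore separate variables. Each coefficient $\int_\Gamma\langle v(\rho\,\cdot),\phi_j\rangle$ solves an Euler equation whose exponents have sum $2-n$. It is $O(\rho^{-r})$ and $r<(n-2)/2$, so it is zero or a multiple of $\rho^{d_j}$, with $d_j$ the larger real exponent. Thus $v=\sum c_j\rho^{d_j}\phi_j$. By discreteness there is $\delta>0$ such that $d_j=1$ or $|d_j-1|\geq\delta$.

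If $d_j=1$, expand $\rho\phi_j$ in Hermite polynomials of $y\in\R^k$. The coefficient of a polynomial of degree $i$ lies in $\mathcal D$ and has $\mathcal L$-eigenvalue $1-i$. By Theorem \ref{jacobi}, $\rho\phi_j$ is the normal part of a skew linear field. So the terms of $v$ with $d_j=1$ add up to some $(A_0x)^\perp$.

The terms are orthogonal for every $\|\cdot\|_\rho$, and their norms scale as $\rho^{d_j-1}$. Compare those with $d_j>1$ at the radii $2\theta$ and $1$. Compare those with $d_j<1$ at the radii $2\theta$ and $\theta^2$, noting that subtracting $(Ax)^\perp$ does not affect them.
\end{proof}

\section{Uniqueness Proof}
\noindent A rigid motion preserving $\bC$ preserves its span and its iterated singular sets, down to $Y_1\times\R^k$ and the axis $\R^k$. Taking sums, it preserves the rank of every $X$. By the Eckart--Young theorem it preserves singular values, and hence $F$. Let $\mathbf G$ be the group of these motions. For a nonempty open set $\Omega\Subset\bC_{\rm reg}$, and $g$ in a bounded set of rigid motions,
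\begin{equation}\label{orbit}
\dist(g,\mathbf G)\leq C\sup_\Omega F\circ g .
\end{equation}
Indeed, $\bC_{\rm reg}$ is connected and analytic. So the right side vanishes only for $g\in\mathbf G$, and a Killing field tangent to $\Omega$ belongs to the Lie algebra of $\mathbf G$. The estimate follows from (\ref{near}) near $\mathbf G$, and from compactness away from $\mathbf G$.\\

\noindent{\bf Definition.} For a varifold $\bV$ and $O\in O(N)$ let
\[
D(\bV,O,\rho)=\rho^{-r-1}\sup_{\spt\bV\cap B_\rho}F\circ O^{-1},\qquad E(\bV,\rho)=\min_{O}D(\bV,O,\rho).
\]
We call $O$ {\it optimal} at radius $\rho$ if it attains the minimum. The {\it orbit} of $\bC$ is the set of all $O\bC$.\\

Let $\bV_i$ be integral $n$-varifolds in $B_2$, with mean curvature at most $1$, that approach the orbit of $\bC$. Supports converge in the Hausdorff sense along with the varifolds, so $E(\bV_i,1)\to0$. If $O_i$ is optimal at radius $1$, it follows that $O_i^{-1}\bV_i\to\bC$. By Allard's theorem \cite{A}, $O_i^{-1}\bV_i$ is eventually a normal graph near any compact subset of $\bC_{\rm reg}$. Taking $\Omega\Subset B_\rho$ in (\ref{orbit}) and using (\ref{near}), we find for fixed $\rho<1$, large $i$ and any $O_i'\in O(N)$ that
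\begin{equation}\label{compare}
\dist(O_i'^{-1}O_i,\mathbf G)\leq C_\rho\big(E(\bV_i,1)+D(\bV_i,O_i',\rho)\big).
\end{equation}

The next statement is a three-ball inequality, in the spirit of \cite{S1}.

\begin{theorem}\label{three}
There are $\theta\in(0,\frac14)$ and $C_0$ such that every integral $n$-varifold $\bV$ in $B_2$ that is sufficiently close to the orbit of $\bC$, and has mean curvature at most $H\leq1$, satisfies
\[
E(\bV,\theta)\leq\tfrac14\max\{E(\bV,1),E(\bV,\theta^2)\}+C_0H .
\]
\end{theorem}

\begin{proof}
Suppose this fails for a given $\theta$. Constants without a subscript will not depend on $\theta$. There are $\bV_i$ approaching the orbit with
\[
\varepsilon_i:=E(\bV_i,\theta)>\tfrac14\max\{E(\bV_i,1),E(\bV_i,\theta^2)\}+iH_i .
\]
Then $\varepsilon_i\to0$ and $H_i=o(\varepsilon_i)$. We may assume that the identity is optimal at radius $1$. Near compact subsets of $\bC_{\rm reg}\cap B_1$, $\bV_i$ is the graph of a normal field $u_i\to0$ in $C^1$, and $w|u_i|\leq4\varepsilon_i$. By elliptic estimates a subsequence of $u_i/\varepsilon_i$ converges in $C^1_{\rm loc}$ to a Jacobi field $v$ with $w|v|\leq4$.

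By (\ref{compare}) we can choose optimal maps at radius $\theta^2$ of the form $\exp(\varepsilon_iA_i)$, with $A_i\to A$ in $\mathfrak{so}(N)$. In the limit $w|v-(Ax)^\perp|\leq4\theta^{2(r+1)}$ on $B_{\theta^2}$. Hence $\|v\|_1+\|v-(Ax)^\perp\|_{\theta^2}\leq C$.

Take $A_0$ from Lemma \ref{linear} and put $\bV_i'=(2\theta)^{-1}\exp(-\varepsilon_iA_0)\bV_i$. The graph functions of $\bV_i'$, divided by $\varepsilon_i$, converge to a Jacobi field $v'$ with $\|v'\|_1\leq C\theta^\delta$. Also $F/\varepsilon_i$ is bounded on $\spt\bV_i'\cap B_1$, uniformly in $i$. Let $\zeta^nF$ attain its maximum over this set at $x_i$. Then
\[
\varepsilon_i\leq D(\bV_i',1,\tfrac12)\leq C(\zeta^nF)(x_i).
\]
It follows that $\zeta(x_i)$ stays away from $0$ and that $H_i=o(F(x_i))$. By Lemma \ref{max}, a subsequence of $x_i$ converges to a point $x\in\bC\cap B_1$ with $\sigma_r\geq\eta\zeta$. This is a regular point, so
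\[
1\leq C\zeta(x)^n|v'(x)| .
\]
In the ball of radius $\eta\zeta(x)/2$ about $x$ we have $\Delta_{\bC}|v'|^2\geq-4s|v'|^2\geq-C\zeta(x)^{-2}|v'|^2$. The mean value inequality on minimal submanifolds gives $|v'(x)|\leq C\zeta(x)^{-n/2}\|v'\|_1$. Hence $1\leq C\theta^\delta$, which is false for small $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) For a stationary cone, $E$ does not depend on the radius. So Theorem \ref{three} gives $E=0$, and the support lies in some $O\bC$. By the constancy theorem the cone is an integer multiple of $O\bC$. Comparing masses shows that the multiple is $1$.

(ii) The tangent cones at $0$ form a connected set of stationary integral cones. Those in the orbit of $\bC$ form a nonempty closed subset, which is open by (i). So $\rho^{-1}\bV$ approaches the orbit as $\rho\to0$. After a dilation, the bounded sequence $E_j=E(\bV,\theta^j)$ satisfies
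\[
E_j\leq\tfrac14\max\{E_{j-1},E_{j+1}\}+C_1\theta^j\qquad(j\geq1).
\]
Let $C_2=\max\{E_0,2C_1\}$ and $\mu=\sup_j(E_j-C_22^{-j})_+$. The inequality gives $\mu\leq\mu/4$. Hence $E_j\leq C_22^{-j}$.

By (\ref{compare}), applied to $\theta^{-j}\bV$, optimal maps $O_j$ at the radii $\theta^j$ can be chosen with $|O_{j+1}-O_j|\leq C2^{-j}$. Their limit $O$ satisfies
\begin{equation}\label{rate}
D(\bV,O,\rho)\leq C\rho^{\alpha_0}\quad\text{for small }\rho,\qquad\theta^{\alpha_0}=\tfrac12 .
\end{equation}
So every tangent cone equals $O\bC$, which must be $\bC$. The rate follows from (\ref{dist}), with $\alpha=\alpha_0/(r+1)$.

(iii) The same argument applies to $E_j=E(\bV,\theta^{-j})$, with $C_1=0$.
\end{proof}

\section{Generalizations}
\noindent\textbf{1.} Part (ii) holds for stationary integral varifolds in any smooth Riemannian manifold. After a local isometric embedding into Euclidean space they have bounded mean curvature, and $l$ was arbitrary.\\

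\noindent\textbf{2.} Under the hypotheses of Theorem \ref{main}, the points at which an integral varifold with bounded mean curvature has a tangent cone in the orbit of $\bC$ lie in countably many $k$-dimensional $C^{1,\alpha_0}$ submanifolds. No null set has to be discarded. To see this, divide these points into countably many sets on each of which (\ref{rate}) and the graphical description over $\Omega$ hold uniformly. For nearby points $x,x'$ of one set, apply (\ref{orbit}) at the scale $\rho=2|x-x'|$ to the motion carrying one tangent cone to the other. The two axes make an angle $O(\rho^{\alpha_0})$, and $x'$ lies within $O(\rho^{1+\alpha_0})$ of the axis through $x$. Whitney's extension theorem now applies.\\

\noindent\textbf{3.} Theorem \ref{convex} needs only $p-q\geq r^2+19r$. In that range, a compactly supported $n$-varifold that is stationary in $\R^N\setminus\bC$ is supported in $\bC$, since $F^4$ cannot have a positive maximum on it. In particular, every compact minimal variety of dimension $n$ with boundary in $\bC$ lies in $\bC$, whatever its multiplicity and whether or not it is stable.\\

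\noindent\textbf{4.} The element $-1\in O(q)$ acts as $1$ on functions on $\mathrm G_r(\R^q)$ and as $-1$ on sections of $W^\perp$, so only even levels occur there. By (\ref{level}), for large $q$ the elements of $\mathcal R_{qr}$ below a fixed multiple of $q$ lie at bounded distance from $0,2q,4q,\ldots$. This gives the description of the exceptional pairs stated in the introduction.

We have not proved uniqueness for those pairs, for small $p$, or for cones of higher multiplicity. Theorem \ref{jacobi} does fail for some sizes: when $p\geq4$ is an even square, $\Sigma_{p2}\subset M_{p2}\times\R$ has non-integrable Jacobi fields of degree one \cite{CT}. This agrees with the factor $r-1$ at the end of Step 5.

\begin{thebibliography}{BCH}
\bibitem[A]{A} W. K. Allard, {\it On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem[AA]{AA} W. K. Allard, F. J. Almgren, {\it On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).
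\bibitem[BCH]{BCH} M. Bordemann, J. Choe, J. Hoppe, {\it The minimality of determinantal varieties}, arXiv:2003.00233.
\bibitem[BL]{BL} H. J. Brascamp, E. H. Lieb, {\it On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. 22 (1976).
\bibitem[CT]{CT} M. Carducci, G. Tortone, {\it The sharp condition for slow convergence in geometric variational problems}, arXiv:2612.50369.
\bibitem[CL]{CL} T. C. Collins, Y. Li, {\it Uniqueness of some cylindrical tangent cones to special Lagrangians}, Geom. Funct. Anal. 33 (2023).
\bibitem[CES]{CES} M. Colombo, N. Edelen, L. Spolaor, {\it The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. 120 (2022).
\bibitem[CJZ]{CJZ} H. Cui, X. Jiao, H. Zhu, {\it Real determinantal and Segre varieties: stability and area minimization}, arXiv:2611.23980.
\bibitem[HZ]{HZ} Y. Huang, X. Zhao, {\it Cylindrical Simons cones at singular points and at infinity}, arXiv:2612.29313.
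\bibitem[KL]{KL} M. Kerckhove, G. Lawlor, {\it A family of stratified area-minimizing cones}, Duke Math. J. 96 (1999).
\bibitem[Ko]{Ko} K. Kozhasov, {\it On minimality of determinantal varieties}, arXiv:2003.01049.
\bibitem[L]{L} Z. Lihn, {\it Uniqueness of the tangent cone $C_{3,3}\times\R^k$}, arXiv:2612.27715.
\bibitem[ML]{ML} M. Marcus, L. Lopes, {\it Inequalities for symmetric functions and Hermitian matrices}, Canad. J. Math. 9 (1957).
\bibitem[S1]{S1} L. Simon, {\it Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem[S2]{S3} L. Simon, {\it Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).
\bibitem[S3]{S4} L. Simon, {\it Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994).
\bibitem[Siu]{Siu} Y.-T. Siu, {\it Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974).
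\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, {\it Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.
\bibitem[T]{T} J. E. Taylor, {\it The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. 103 (1976).
\bibitem[W]{W} B. White, {\it Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. 102 (2016).
\end{thebibliography}

\end{document}
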